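\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\bH{\mathbf{H}}
\newcommand\bL{\mathbf{L}}
\newcommand\bM{\mathbf{M}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Products of theta divisors via monodromy]{A characterization of products of theta divisors via monodromy}
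\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Pareschi's conjecture that a variety of maximal Albanese dimension with holomorphic Euler characteristic one is birational to a product of theta divisors, provided that its Albanese image is not fibered by tori.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Its \emph{irregularity} and its \emph{holomorphic Euler characteristic} are
$$
q(X):=h^1(X,\cO_X),\qquad \chi(X):=\sum_j(-1)^jh^j(X,\omega_X).
$$
One says that $X$ has \emph{maximal Albanese dimension} if the Albanese map $X\to\Alb X$ is generically finite onto its image. A subvariety of an abelian variety is \emph{fibered by tori} if it is invariant under a nonzero abelian subvariety. By Ueno's theorem, this happens exactly when it is not of general type.

Ein and Lazarsfeld \cite{EL} showed that $\chi(X)\geq1$ if $X$ has maximal Albanese dimension and its Albanese image is not fibered by tori. We determine the case of equality.

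\begin{theorem}\label{main1}
Let $X$ be a smooth projective variety of maximal Albanese dimension whose Albanese image is not fibered by tori. Then $\chi(X)=1$ if and only if $X$ is birational to a product of theta divisors.
\end{theorem}

The factors are understood in the following sense.

\begin{definition*}
A \emph{theta divisor} is an irreducible divisor which defines a principal polarization on an abelian variety of dimension at least two.
\end{definition*}

Theta divisors have rational singularities \cite{EL}, so their resolutions have $\chi=1$. This is the easy direction of Theorem \ref{main1}. Applying the other direction to a resolution of a subvariety gives the following.

\begin{corollary}\label{cor}
Let $Y$ be a subvariety of general type of an abelian variety. If a resolution of $Y$ has holomorphic Euler characteristic one, then $Y$ is birational to a product of theta divisors.
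\end{corollary}

Theorem \ref{main1} was conjectured by Pareschi (see \cite{JLT}). For surfaces it follows from the classification of surfaces with $p_g=q\geq3$, which was completed in \cite{HP1} and \cite{Pi}. Hacon and Pardini \cite{HP2} proved that $q(X)\leq2n$ when $\chi(X)=1$, with equality only if $X$ is birational to a product of curves of genus two. A single theta divisor is characterized in \cite{BLNP}, \cite{LP} and \cite{P} under assumptions on the cohomological support loci. The closest earlier result is due to Jiang, Lahoz and Tirabassi \cite{JLT}, who proved the conjecture when the Albanese image is normal.

Like these authors, we start from the fact that the Fourier--Mukai transform of $\omega_X$ is torsion-free of rank one. We use it to show that, for every quotient of $\Alb X$, exactly one irreducible local system in the cohomology of the fibers contributes to $\chi(X)$. This reduces the conjecture to the case in which the Albanese image is a divisor. There the difficulty is that a non-normal divisor can lift to a ramified cover of the abelian variety. We show that such a cover would make the Hodge bundles of the fibers flat along an abelian subvariety. The next theorem then leads to a contradiction.

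\begin{theorem}\label{main2}
Let $f\colon Y\to C$ be a semistable fibration from a smooth projective variety to a curve, with general fiber $F$ of positive dimension. Let $b\colon Y\to K$ be a morphism to an abelian variety which maps $F$ birationally onto an ample divisor. Then
$$
\chi(Y)\geq\chi(F)\cdot\chi(C).
$$
If equality holds, then the images in $K$ of the general fibers are translates of each other.
\end{theorem}

Example \ref{ex1} explains why the assumption on the Albanese image is needed in Theorem \ref{main1}. By Example \ref{ex2}, the subvariety in Corollary \ref{cor} need not itself be a product.

Section \ref{prelimsec} collects results on generic vanishing, Hodge theory and local systems. The two theorems are proved in Section \ref{pfsec}, and the examples are in Section \ref{exsec}.

\section{Preliminaries}\label{prelimsec}

All varieties are complex. For an abelian variety $A$, we identify $\widehat A=\Pic^0A$ with the group of unitary characters of $\pi_1(A)$. The same letter denotes a character, its local system, its line bundle, and their pullbacks.

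Let $a\colon X\to A$ be a morphism from a smooth projective variety. Put
$$
V^i:=\{\psi\in\widehat A\mid H^i(X,\omega_X\otimes\psi)\neq0\},\qquad
\bH(\psi):=\bigoplus_jH^j(X,\omega_X\otimes\psi).
$$
Cup product makes $\bH(\psi)$ a graded module over $\bigwedge H^{0,1}(A)$. Each $\alpha\in H^{0,1}(A)$ turns such a module $\bM$ into a complex, whose cohomology we denote by $H^i(\bM,\alpha)$.

\begin{theorem}[{\cite{GL}, \cite{CJ}, \cite{PP}}]\label{gv}
Suppose that $a$ is birational onto a subvariety of general type.
\begin{enumerate}
\item The loci $V^0\supseteq V^1\supseteq\cdots$ are finite unions of translates of abelian subvarieties, and $\codim V^i>i$ for $i>0$.
\item For small $\alpha$, we have $H^i(\bH(\psi),\alpha)\cong H^i(X,\omega_X\otimes\psi\otimes\exp\alpha)$.
\item There is a torsion-free sheaf $\mathcal T$ of rank $\chi(X)$ on $\widehat A$ with the following property. The minimal free resolution of its completed stalk at $\psi$ is dual to the complex $\bH(\psi)\otimes\widehat\cO_{\widehat A,\psi}$, whose differential at $\alpha$ is cup product with $\alpha$.
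\end{enumerate}
\end{theorem}

\begin{lemma}\label{summand}
In the situation of Theorem \ref{gv}, the following hold.
\begin{enumerate}
\item Let $\bM\neq0$ be a graded direct summand of $\bH(\psi)$. For $i>0$, the set of $\alpha$ with $H^i(\bM,\alpha)\neq0$ has codimension greater than $i$. For general $\alpha$, we have $H^0(\bM,\alpha)\neq0$. The same is true for a disjoint union of such varieties $X$.
\item If $\chi(X)=1$, then $\bH(\psi)$ is indecomposable.
\item If $\chi(X)=1$, then a component of $V^1$ of codimension $c$ is contained in $V^{c-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The codimension bound follows from parts (1) and (2) of Theorem \ref{gv}. The summand $\bM$ gives the minimal resolution of a nonzero torsion-free module, whose rank is the generic dimension of $H^0(\bM,\alpha)$. This proves (1) and (2).

If $\chi(X)=1$, then $\mathcal T$ is a line bundle tensored with the ideal of a subscheme supported on $V^1$. At a general point of a component of codimension $c$, this ideal has projective dimension $c-1$. This gives (3).
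\end{proof}

\begin{theorem}[{\cite{BLNP}, \cite{LP}, \cite{P}}]\label{theta}
Let $X$ have maximal Albanese dimension, with $\chi(X)=1$ and $q(X)>\dim X$. If the loci $V^i$ of the Albanese map are finite for $i>0$, then this map is birational onto a theta divisor.
\end{theorem}

By a \emph{variation} on a subvariety $Y$ of an abelian variety $B$ we mean a polarizable complex variation of Hodge structure on a smooth dense Zariski open subset of $Y$, which we shrink freely. The \emph{index} of a Hodge component of type $(p,p')$ is $p$. We write $\IH^i(Y,W)$ for intersection cohomology, in degrees $0\leq i\leq2\dim Y$. All our variations are summands of geometric ones twisted by unitary characters. We use three facts about them.

\smallskip
\noindent(H1) (Deligne \cite{D}.) The local system of a variation is semisimple. Each irreducible constituent underlies a variation, unique up to a shift of the types. The isotypic decomposition is a decomposition of variations, with constant Hodge structures as multiplicity spaces.

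\smallskip
\noindent(H2) (Saito \cite{S1}, \cite{S2}; see \cite{PPS} for complex coefficients.) An irreducible variation $W$ has an associated torsion-free sheaf $S(W)$ on $Y$. It extends the tensor product of $\omega_Y$ with the Hodge bundle of largest index. Let $p\colon X\to Y$ be surjective with $X$ smooth projective and general fiber of dimension $g$. Then $R^jp_*(\omega_X\otimes\psi)$ is the sum of the sheaves $S(W)$ over the irreducible summands $W$ of $R^{g+j}p_*\psi$ which have a component of index $g$. Likewise, let $W$ be a variation on $B$ with largest index $g$, and let $r\colon B\to B/E$ be the quotient by an abelian subvariety of dimension $m$. Then $R^ir_*S(W)$ is described in the same way by the component of index $g+m$ of $t\mapsto\IH^{m+i}(r^{-1}(t),W)$. The decomposition and hard Lefschetz theorems hold, and these identifications are compatible with the degenerate Leray spectral sequences.

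\smallskip
\noindent(H3) (Pareschi--Popa--Schnell \cite{PPS}.) For general $\lambda\in\widehat B$, the sheaf $S(W)\otimes\lambda$ has no higher cohomology. We have $\chi(S(W))=0$ if and only if there is a quotient $r\colon B\to B/E$ with $E\neq0$ such that $Y$ is $E$-invariant and $W=r^*W_0\otimes\lambda$ for some variation $W_0$ and some $\lambda\in\widehat B$. In this case $W$ is called \emph{negligible}.
\smallskip

Now let $W$ be a local system on a dense Zariski open subset of $B$ itself. Let $\Sing W$ be the union of the prime divisors around which $W$ has nontrivial monodromy. Let $E(W)$ be the largest abelian subvariety leaving $\Sing W$ invariant. The image of $\pi_1(E(W))$ is central in $\pi_1(B\setminus\Sing W)$. Hence an irreducible variation can be written as
\begin{equation}\label{descent}
W=r^*W_0\otimes\lambda,\qquad r\colon B\to B/E(W),\qquad E(W_0)=0,
\end{equation}
and it is negligible exactly when $E(W)\neq0$.

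\begin{definition}
Let $E',E''\subseteq B$ be abelian subvarieties. A divisor on $B$ is \emph{$(E',E'')$-split} if each of its components is invariant under $E'$ or under $E''$. An irreducible variation $W$, written as in \eqref{descent}, \emph{comes from} a variation $M$ if $W_0$ is a constituent of $t\mapsto\IH^\bullet(r^{-1}(t),M\otimes\lambda^{-1})$.
\end{definition}

Let $U$ be the complement of an $(E',E'')$-split divisor, and let $u\in U$ be general. Put $U'=E'\cap(U-u)$ and $U''=E''\cap(U-u)$. Then
\begin{equation}\label{box}
\{(x,y)\in E'\times E''\mid x+y+u\in U\}=U'\times U''.
\end{equation}

\begin{lemma}\label{kunneth}
Let $W$ be irreducible with $\IH^1(B,W)\neq0$. If $\Sing W$ is $(E',E'')$-split, then $E'\subseteq E(W)$ or $E''\subseteq E(W)$.
\end{lemma}

\begin{proof}
Take $U=B\setminus\Sing W$, and let $\Gamma',\Gamma''$ be the images of $\pi_1(U'),\pi_1(U'')$ in $\pi_1(U)$. They are normal, because they come from general fibers of morphisms. They commute by \eqref{box}.

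Suppose that neither inclusion holds. Then both groups act nontrivially on $W$, so neither has nonzero invariants. Thus $H^1(U,W)$ injects into $H^1(\Gamma',W)^{\Gamma''}$. By Clifford's theorem $W$ is a semisimple $\Gamma''$-module, so some element of the augmentation ideal of $\C[\Gamma'']$ acts on $W$ as the identity. It then acts as the identity on $H^1(\Gamma',W)$, and hence $H^1(U,W)=0$. But $\IH^1(B,W)$ injects into this group.
\end{proof}

\begin{lemma}\label{inherit}
Let $R$ be a local system of rank one with $R^2=\C$. Let $M$ be an irreducible variation, and let $E\subseteq E(M\otimes R)$ be an abelian subvariety. If $W$ comes from $M$ and $\Sing R$ is $(E(W),E)$-split, then $E\subseteq E(W\otimes R)$.
\end{lemma}

\begin{proof}
Apply \eqref{box} to $\Sing R\cup\Sing(M\otimes R)$, with $E'=E(W)$ and $E''=E$. The group $\pi_1(U'')$ acts on $M\otimes R$ through a character of $\pi_1(E)$. So $M$ pulls back to an exterior product $M'\boxtimes\tau$, where $\tau$ differs from $R|_{U''+u}$ by such a character. Taking cohomology along $E'$, we see that $W|_{U''+u}$ is a sum of copies of $\tau$. Therefore $W\otimes R$ has no local monodromy on a general coset of $E$, which is the assertion.
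\end{proof}

\section{Proofs of main results}\label{pfsec}

We begin with Theorem \ref{main2}, which is independent of the rest of this section.

\begin{proof}[Proof of Theorem \ref{main2}]
Put $g=\dim F$. Let $\Omega\subseteq\widehat K$ be the complement of the locus $V^1$ of $F$. It does not depend on the smooth fiber $F$, and its complement has codimension at least two. For $\psi\in\Omega$, Hodge symmetry and Serre duality give $H^0(F,\Omega_F^{g-1}\otimes\psi)=0$.

Let $\psi\in\Omega$ be torsion. The higher direct images of $\omega_Y\otimes\psi$ are torsion-free of rank zero, so they vanish. Riemann--Roch gives
$$
\chi(Y)-\chi(F)\chi(C)=\deg f_*(\omega_{Y/C}\otimes\psi).
$$
This bundle is a summand of the Hodge bundle of an \'etale cover of $Y$. By Griffiths' curvature formula, as used in \cite{F}, its degree is nonnegative, and is zero only if the Kodaira--Spencer maps
$$
H^0(F,\omega_F\otimes\psi)\longrightarrow H^1(F,\Omega_F^{g-1}\otimes\psi)
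$$
vanish. This proves the inequality. From now on assume equality.

Let $\D\subseteq C$ be a small general disc with coordinate $t$. Let $\mathcal W$ be the vector bundle on $\Omega\times\D$ with fibers $H^0(F_t,\omega_{F_t}\otimes\psi)$. It has rank $\chi(F)>0$. Tensor the sequence
$$
0\longrightarrow dt\wedge\Omega^{g-1}_{Y/\D}\longrightarrow\Omega_Y^g\longrightarrow\omega_{Y/\D}\longrightarrow0
$$
with the Poincar\'e bundle and push it forward to $\Omega\times\D$. The first term has no sections on any fiber, so its direct image is zero and its first higher direct image is torsion-free. The connecting map is the Kodaira--Spencer map. It is zero, because torsion points are dense. Hence every local section $s$ of $\mathcal W$ lifts uniquely to a $\psi$-valued holomorphic $g$-form $\tilde s$ on the total space.

For $\gamma\in H^0(K,\Omega_K^1)$ and a flat holomorphic connection $\delta$ on $\psi$, define
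$$
b^*\gamma\wedge\tilde s=dt\wedge\Phi(\gamma)s,\qquad \delta\tilde s=dt\wedge\nabla^\delta s.
$$
Then $\Phi(\gamma)$ is an endomorphism of $\mathcal W$, the operator $\nabla^\delta$ is a covariant derivative on $\mathcal W|_{\{\psi\}\times\D}$, and $\nabla^{\delta+\gamma}=\nabla^\delta+\Phi(\gamma)$.

Fix $t$, a form $\gamma'$, and a product $\Psi$ of endomorphisms of the form $\Phi(\cdot)$. Consider the function
$$
(\psi,\delta)\longmapsto\tr\big(\Psi\cdot\nabla^\delta\Phi(\gamma')\big).
$$
The pairs $(\psi,\delta)$ form the universal vector extension of $\widehat K$ (see \cite{MM}). Its sheaf of fiberwise affine functions is an extension
$$
0\longrightarrow\cO_{\widehat K}\longrightarrow\mathcal A\longrightarrow H^0(K,\Omega^1_K)^*\otimes\cO_{\widehat K}\longrightarrow0
$$
whose connecting map to $H^1(\widehat K,\cO_{\widehat K})$ is bijective. Thus $H^0(\widehat K,\mathcal A)=\C$. Our function is a section of $\mathcal A$ over $\Omega$. It extends by Hartogs' theorem, so it is constant, and its linear part vanishes:
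$$
\tr\big(\Psi\cdot[\Phi(\gamma),\Phi(\gamma')]\big)=0.
$$

On each fiber of $\mathcal W$, the algebra generated by the $\Phi(\gamma)$ is therefore commutative modulo its radical. So there is a common eigenvector $s$, say $\Phi(\gamma)s=\gamma(v)s$ with $v\in T_0K$. At a point of $F_t$ where $s\neq0$, the kernel of $\tilde s$ is spanned by a vector $\xi$ with $dt(\xi)=1$. The equations $(b^*\gamma-\gamma(v)dt)\wedge\tilde s=0$ say that $db(\xi)=v$. Hence $(v,\partial_t)$ is tangent to the image of $f^{-1}(\D)$ in $K\times\D$ along the whole fiber over $t$. Since $b(F_t)$ is ample, $v=v(t)$ is determined by this property and is holomorphic in $t$. Integrating $v(t)$ shows that the divisors $b(F_t)$ are translates of each other. This is a constructible condition, so it holds for the general fibers over $C$.
\end{proof}

Until the proof of Theorem \ref{main1}, assume that $\chi(X)=1$ and that the Albanese map $a\colon X\to A$ is birational onto a subvariety of general type. Let $K\subseteq A$ be an abelian subvariety, let $B=A/K$, and let $p\colon X\to B$ be the induced map. Let $g$ be the dimension of a general fiber of $X\to p(X)$. Each component of this fiber is birational to a subvariety of general type of a coset of $K$.

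For $\psi\in\widehat A$, let $\cC(K,\psi)$ be the set of irreducible variations on $p(X)$ which occur in some $R^{g+j}p_*\psi$ with a component of index $g$. By (H1) and (H2),
\begin{equation}\label{decomp}
R^jp_*(\omega_X\otimes\psi)=\bigoplus_{W\in\cC(K,\psi)}S(W)\otimes\bM_W^j
\end{equation}
for vector spaces $\bM^j_W$. Cup product with a class in $H^{0,1}(K)$ is flat and preserves the index. So $\bM_W$ is a graded $\bigwedge H^{0,1}(K)$-module. It is a summand of the module $\bH(\psi)$ of a general fiber, and Lemma \ref{summand}(1) applies to it. The trivial variation $\C$ belongs to $\cC(K,1)$, because it occurs in $R^{2g}p_*\C$.

\begin{lemma}\label{principal}
Exactly one $W\in\cC(K,\psi)$ is not negligible. It satisfies $\chi(S(W))=1$, and $\bM_W$ is indecomposable.
\end{lemma}

\begin{proof}
For general $\lambda\in\widehat B$, \eqref{decomp} and (H3) give an isomorphism of modules
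$$
\bH(\psi\lambda)=\bigoplus_WH^0(B,S(W)\otimes\lambda)\otimes\bM_W,
$$
where $H^{0,1}(A)$ acts on the second factors through $H^{0,1}(K)$. The left side is indecomposable by Lemma \ref{summand}(2).
\end{proof}

We call this $W$ the \emph{principal} member of $\cC(K,\psi)$. In the next two lemmas we assume that $p$ is surjective.

\begin{lemma}\label{comes}
Every negligible $W\in\cC(K,\psi)$ comes from the principal member $M$.
\end{lemma}

\begin{proof}
Write $W$ as in \eqref{descent}, and let $K'\subseteq A$ be the preimage of $E(W)$. By (H2), $W_0$ belongs to $\cC(K',\psi\lambda^{-1})$. It is not negligible, so it is the principal member. On the other hand,
$$
\sum_i(-1)^i\chi\big(R^ir_*S(M\otimes\lambda^{-1})\big)=\chi(S(M))=1.
$$
Hence the cohomology of $M\otimes\lambda^{-1}$ along the fibers of $r$ contains a non-negligible member of $\cC(K',\psi\lambda^{-1})$. This must be $W_0$.
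\end{proof}

\begin{lemma}\label{link}
For every negligible $W\in\cC(K,1)$, there is $W^+\in\cC(K,1)$ such that
$$
E(W^+)\subsetneq E(W)\quad\text{and}\quad \IH^1(B,W^*\otimes W^+)\neq0.
$$
If $W=\C$, it can be chosen so that $\IH^1(B,W^+)$ has a nonzero component of index $g+1$, where $W^+$ is normalized to have largest index $g$.
\end{lemma}

\begin{proof}
Keep the notation of the previous proof, and put $m=\dim E(W)$ and $\Lambda^i=\bigwedge^iH^{0,1}(E(W))$. Let $\bM$ be the module attached to $W_0\in\cC(K',\lambda^{-1})$. By (H2), the Leray filtration for $r\circ p$ induces a filtration of $\bM$ by submodules, with graded pieces
$$
\bigoplus_{W'\in\cC(K,1)}\bL^i_{W'}\otimes\bM_{W'}^j\qquad\text{in degree }i+j.
$$
Here $\bL^i_{W'}$ is the multiplicity space of $W_0$, with largest index $g+m$, in $t\mapsto\IH^{m+i}(r^{-1}(t),W'\otimes\lambda^{-1})$. We have $\bL^i_W=\Lambda^i$. For $W'\neq W$ we have $\bL^m_{W'}=0$, since otherwise hard Lefschetz would give a nonzero map $r^*W_0\to W'\otimes\lambda^{-1}$.

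We claim that $\bL^{m-1}_{W^+}\neq0$ for some $W^+\neq W$. Suppose not. Take a general $x\in H^{0,1}(K)$, lift it to $H^{0,1}(K')$, and let $z\in\Lambda^1$. By Lemma \ref{summand}(1), the first page of the spectral sequence of the filtered complex $(\bM,x+z)$ is concentrated in the row $j=0$, and $H:=H^0(\bM_W,x)$ is nonzero. So this row computes $H^\bullet(\bM,x+z)$. Its last two terms are $\Lambda^{m-1}\otimes H$ and $\Lambda^m\otimes H$. Its differential is $d_x+z\wedge$, where $d_x^2=0$ and $d_x$ anticommutes with $\Lambda^1$.

Choose a basis $e_k$ of $\Lambda^1$. On $\Lambda^{m-1}\otimes H$ we can write $d_x=\sum_k(e_k\wedge)\otimes\phi_k$ with $\phi_k\in\operatorname{End}H$. By anticommutation, the same formula holds on $\Lambda^{m-2}\otimes H$. Then $d_x^2=0$ shows that the $\phi_k$ commute. Let $c_k$ be their eigenvalues on a common eigenvector in $H^*$, and take $z=-\sum c_ke_k$. For this $z$ the last differential is not surjective, so $H^m(\bM,x+z)\neq0$. Since $x$ is general, $H^m(\bM,\cdot)$ is nonzero on a set of codimension at most $m$. This contradicts Lemma \ref{summand}(1) and proves the claim.

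By hard Lefschetz, $W_0$ is a constituent of $t\mapsto\IH^1(r^{-1}(t),W^+\otimes\lambda^{-1})$. The decomposition theorem now gives $\IH^1(B,W^*\otimes W^+)\neq0$. When $W=\C$, the class obtained has index $(g+m)-(m-1)=g+1$. Finally, $\Sing W_0$ is invariant under $r(E(W^+))$, so $E(W^+)\subseteq E(W)$. If these were equal, then \eqref{descent} and $\bL_{W^+}\neq0$ would force $W^+=W$.
\end{proof}

The main step is the case of a divisor.

\begin{proposition}\label{divisor}
If $q(X)=\dim X+1$, then $a(X)$ is a theta divisor.
\end{proposition}

\begin{proof}
The divisor $a(X)$ is ample, so $p$ is surjective whenever $K\neq0$. Call $K$ \emph{good} if the general fiber $F$ of $p$ is connected and $\pi_1(F)\to\pi_1(K)$ is onto. In that case $\pi_1(p^{-1}U)\to\pi_1(A\times_BU)$ is onto for every dense Zariski open $U\subseteq B$. The subvariety $K=A$ is good, since $a$ is the Albanese map.

By Theorem \ref{theta}, it is enough to show that $V^1$ is finite. Suppose that it has a component $\psi\cdot\widehat B$ with $B=A/K\neq0$. Then $\dim K\geq2$ and $g=\dim K-1$. By Lemma \ref{summand}(3) and (H3), the sheaf $R^gp_*(\omega_X\otimes\psi)$ has positive Euler characteristic. If $K$ were good, this sheaf would be zero or an element of $\widehat B$. So $K$ is not good. Enlarging $K$, we may assume that it is maximal among the abelian subvarieties which are not good. This has the following consequence.
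\begin{equation}\label{max}\tag{$\star$}
\parbox{0.8\textwidth}{A nontrivial negligible irreducible variation on $B$ remains nontrivial and irreducible when pulled back to $X$.}
\end{equation}

Let $X\dashrightarrow Z\xrightarrow{\pi}B$ be a smooth model of the Stein factorization of $p$. A $1$-form on $Z$ pulls back to a form on $A$ which vanishes on an ample divisor of a coset of $K$. Hence
\begin{equation}\label{qZ}
H^1(Z,\C)=H^1(B,\C).
\end{equation}
Write $\cC=\cC(K,1)$, and let $M$ be its principal member. By Lemma \ref{link} for $W=\C$, there is a nontrivial $N\in\cC$ with a nonzero class $\theta\in\IH^1(B,N)$ of index $g+1$.

\smallskip
\noindent\emph{Step 1. There is a character $\psi$ such that the principal member $R$ of $\cC(K,\psi)$ has rank one and $R^2=\C$. Moreover, if $W=N$ or $W\in\cC$ is nontrivial and negligible, then $W\otimes R$ is a negligible member of $\cC(K,\psi)$.}

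(a) Suppose that $d=\deg\pi>1$, and take $\psi=1$. The constituents of $\pi_*\C=R^{2g}p_*\C$ belong to $\cC$. By \eqref{max}, the nontrivial ones are not negligible. So they all equal $R:=M$. By \eqref{qZ} we have $\IH^1(B,R)=0$, and therefore $N$ is negligible.

Let $W\in\cC$ be nontrivial and negligible. Over $Z$, the cohomology of the fibers of $X$ is the sum of its constant part and its other isotypic components. Both summands are stable under $H^{0,1}(K)$. The first contributes to $\bM_R$, and $\bM_R$ is indecomposable, so the second does not. By \eqref{max} and adjunction, $\pi^*W$ embeds in the second summand. For every constituent $W'$ of $\pi_*\pi^*W=W\otimes\pi_*\C$, the variation $\pi^*W'$ surjects onto $\pi^*W$. So $W'$ belongs to $\cC$. It differs from $R$, so it is negligible, and $\pi^*W'\cong\pi^*W$ by \eqref{max}. By Frobenius reciprocity, there are exactly $d$ such constituents and they are pairwise distinct. For any two of them, $R$ is a constituent of $W'^*\otimes W''$.

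(b) Suppose that $\deg\pi=1$. Then the image of $\pi_1(F)$ is a proper subgroup of finite index in $\pi_1(K)$. Choose $\psi$ of prime order $d$ which is trivial on $F$ and nontrivial on $K$. Then $\psi=p^*R$ on an open subset of $X$, where $R$ has rank one and $R^d=\C$. For $0<j<d$, the local system $R^j\otimes\psi^{-j}$ is nontrivial on an open subset of $A$ and becomes trivial on $X$. By the maximality of $K$, it follows that $R^j$ is not negligible. Since $\cC(K,\psi^j)=\cC\otimes R^j$, Lemma \ref{principal} shows that $W\otimes R^j$ is negligible for every nontrivial $W\in\cC$.

It remains to show that $d=2$. If $d>2$, then in both cases there are negligible variations $N',N''$ such that $\Sing R$ is contained in the union of the singular divisors of any two of $N,N',N''$, and such that $\Sing N\subseteq\Sing N'\cup\Sing R$. Indeed, take two further constituents of $\pi_*\pi^*N$ in case (a), and take $N\otimes R$ and $N\otimes R^2$ in case (b). Thus $\Sing N$ is $(E(N'),E(N''))$-split. By Lemma \ref{kunneth}, we may assume that $E(N')\subseteq E(N)$. Then $E(N')\subseteq E(R)=0$, a contradiction.

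\smallskip
From now on put $\Delta=\Sing R$ and $E=E(N\otimes R)\neq0$.

\smallskip
\noindent\emph{Step 2. If $\Delta$ is $(E',E'')$-split, then it is $(E',E)$-split or $(E'',E)$-split.}

Write $N=r^*N_0\otimes R\otimes\lambda$ with $r\colon B\to B/E$, and put $E_t=r^{-1}(t)$. Since $E(R)=0$, we have $E\not\subseteq E(N)$, and $N$ has no invariants on a general $E_t$. So the restriction of $\theta$ to $E_t$ is nonzero. These restrictions define a nonzero, hence injective, map of local systems
$$
N_0^*\longrightarrow\big(t\mapsto\IH^1(E_t,R\otimes\lambda)\big).
$$
As $\theta$ has index $g+1$, this map factors through the dual of the component of index $g$ of $N_0$. So $N_0$ has only one Hodge component, and its monodromy is unitary.

We claim that $\Sing N$ is $(E',E'')$-split. Let $T\subset B/E$ be a prime divisor which is invariant under neither $E'$ nor $E''$. Write $\Delta=\Delta'+\Delta''$, with $\Delta'$ invariant under $E'$ and $\Delta''$ invariant under $E''$. The set of $t$ for which $\Delta'$ does not cut a reduced divisor on $E_t$ is a proper closed $E'$-invariant subset, so it does not contain $T$. The same holds for $\Delta''$.

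Take a small general disc $\D$ transverse to $T$, and identify $r^{-1}(\D)$ with $E\times\D$. Let $C\subseteq E$ be a general complete intersection curve. Each of $\Delta'$ and $\Delta''$ cuts disjoint sections on $C\times\D$. So the branch points of the double cover of $C\times\D$ defined by $R$ collide at most in pairs, and its special fiber is nodal. By the Picard--Lefschetz formula, the monodromy around $T$ is unipotent on $\IH^1(C\times\{t\},R\otimes\lambda)$. By the Lefschetz theorem, this space contains $\IH^1(E_t,R\otimes\lambda)$. The monodromy of $N_0$ around $T$ is therefore both unipotent and unitary, so it is trivial. This proves the claim.

By Lemma \ref{kunneth}, $\Sing N$ is invariant under $E'$ or under $E''$. Step 2 follows, because $\Delta\subseteq\Sing N\cup\Sing(N\otimes R)$.

\smallskip
\noindent\emph{Step 3. We have $E\subseteq E(M\otimes R)$.}

In case (a) this is clear, since $M=R$. In case (b), repeated use of Lemma \ref{link} leads from $N$ to $M$. So it suffices to show that
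$$
E':=E(W\otimes R)\ \subseteq\ E'':=E(W^+\otimes R)
$$
whenever $W\in\cC$ is nontrivial and negligible. Some constituent $Q$ of
$$
W^*\otimes W^+=(W\otimes R)^*\otimes(W^+\otimes R)
$$
has $\IH^1(B,Q)\neq0$. By Lemma \ref{kunneth}, $E(Q)$ contains $E'$ or $E''$. In the first case $E'\subseteq E''$, because $W^+\otimes R$ is a constituent of $W\otimes R\otimes Q$.

In the second case we get $E''\subseteq E'$ in the same way. Then $\Delta\subseteq\Sing W\cup\Sing(W\otimes R)$ is $(E'',E(W))$-split. By Lemma \ref{comes}, $W^+\otimes R$ comes from $R$. Lemma \ref{inherit} now gives $E(W)\subseteq E(W^+)$, contrary to Lemma \ref{link}.

\smallskip
\noindent\emph{Step 4. Every $W\in\cC$ has scalar monodromy on a general coset of $E$.}

It is enough to show that $E\subseteq E(W)$ or $E\subseteq E(W\otimes R)$. This is clear for $W=\C$, and it is Step 3 for $W=M$. For any other $W$, Step 1 and Lemma \ref{comes} show that $W$ comes from $M$ and $W\otimes R$ comes from $R$. The divisor $\Delta$ is $(E(W),E(W\otimes R))$-split. By Step 2, it is $(E(W),E)$-split or $(E(W\otimes R),E)$-split. In either case Lemma \ref{inherit} gives the assertion.

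\smallskip
\noindent\emph{Step 5. The contradiction.}

Let $F_z$ be the fiber of $X$ over $z\in Z$, and let $Z_t$ be a general fiber of $Z\to B/E$. The latter is irreducible by the maximality of $K$. Let $C$ be a smooth curve mapping to $Z_t$ through two general points. After a finite base change, the family $F_z$ has a semistable model $f\colon Y\to C$, and $C\to B$ lifts to $A$. Subtracting this lift from $a$ gives a morphism $Y\to K$.

By Step 4 and (H1), the Hodge bundles $R^jf_*\omega_{Y/C}$ are flat over the smooth locus of $f$. They have degree zero, because $f$ is semistable. Hence $\chi(Y)=\chi(F_z)\chi(C)$. By Theorem \ref{main2}, the varieties $a(F_z)$ for general $z\in Z_t$ are translates of each other.

Let $\Gamma\subset K$ be the finite stabilizer of a general $a(F_z)$. Comparing $a(F_z)$ with a fixed member defines a morphism $u_t\colon Z_t\to A/\Gamma$, unique up to translation. After a generically finite base change of $B/E$, the maps $u_t$ fit together to a rational map. So for each $1$-form $\gamma$ on $A/\Gamma$, the classes of the forms $u_t^*\gamma$ are flat in $t$. They are also single-valued. By the global invariant cycle theorem and \eqref{qZ}, they are the restrictions of a $1$-form on $B$. Thus $du_t$ is a constant linear map $T_0E\to T_0A$, independent of $t$, which lifts the inclusion of $T_0E$ in $T_0B$. Its image consists of vector fields tangent to $a(X)$. This is impossible, because $a(X)$ is ample.
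\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $a\colon X\to A$ be the Albanese map, and assume $\chi(X)=1$. No variation on $a(X)$ is negligible. By (H2) and (H3), the generic local system $a_*\C$ is therefore irreducible, so $a$ is birational onto its image. We argue by induction on $k=q(X)-\dim X\geq1$. The case $k=1$ is Proposition \ref{divisor}.

Let $k\geq2$. The locus $V^1$ contains the trivial character. Choose a component $\psi\cdot\widehat B$ of it, with $B=A/K$ and $c=\dim K$. By Lemma \ref{summand}(3) and (H3), the torsion-free sheaf $R^{c-1}p_*(\omega_X\otimes\psi)$ on $p(X)$ is nonzero. Hence the general fiber has dimension at least $c-1$. Its image is not a whole coset of $K$, so $p(X)$ has codimension $k-1$ in $B$. Now divide $B$ by the connected stabilizer of $p(X)$, and enlarge $K$ accordingly. Then $p(X)$ is of general type and still has codimension $k-1$. It has positive dimension because it generates $B$. The general fiber $F$ has dimension $g=\dim K-1$.

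No variation on $p(X)$ is negligible, so Lemma \ref{principal} gives $\cC(K,1)=\{\C\}$ and $\chi(X')=1$ for a resolution $X'$ of $p(X)$. In particular $R^{2g}p_*\C$ is constant, and $F$ is connected. By \eqref{decomp}, we have $\chi(F)\chi(X')=\chi(X)$, so $\chi(F)=1$. The constant part of $R^{2g-1}p_*\C$ contains the component of index $g$ and its complex conjugate, so it is everything. By duality $R^1p_*\C$ is constant. Hence $H^1(X,\C)\to H^1(F,\C)$ is onto, and $\Alb F\to K$ is an isogeny.

By Proposition \ref{divisor}, $F$ maps birationally onto a theta divisor in $\Alb F$. The isogeny $\Alb F\to K$ and the class of this divisor are discrete data, so they are the same for all general fibers. Therefore $a(F_y)=Y_0+u(y)$ for general $y\in p(X)$, with $Y_0$ fixed and $u(y)\in A$. The stabilizer of $Y_0$ is finite and acts freely on an equivariant resolution. Its order divides $\chi(F)=1$. So $u(y)$ is unique and defines a rational map. It follows that
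$$
x\longmapsto\big(a(x)-u(p(x)),\,p(x)\big)
$$
is a birational map from $X$ to $Y_0\times p(X)$, and $X$ is birational to $F\times X'$. The Albanese image of $X$ is the product of those of $F$ and $X'$. Thus $X'$ satisfies the assumptions of the theorem with $q(X')-\dim X'=k-1$, and we conclude by induction.
\end{proof}

\section{Examples}\label{exsec}

The first example concerns the assumption on the Albanese image in Theorem \ref{main1}.

\begin{example}\label{ex1}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $n\geq2$. Let $a\colon X\to A$ be a double cover branched along a smooth member of $|2\Theta|$, with $a_*\omega_X=\cO_A\oplus\cO_A(\Theta)$. Then $X$ is of general type and of maximal Albanese dimension, with $\chi(X)=1$ and $q(X)=n$. A product of $k$ theta divisors of total dimension $n$ has irregularity $n+k$, so $X$ is not birational to such a product.
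\end{example}

The second shows that the conclusion of Corollary \ref{cor} is only birational. It also shows that Proposition \ref{divisor} needs $A$ to be the Albanese variety.

\begin{example}\label{ex2}
For $i=1,2$, let $C_i$ be a bielliptic curve of genus two with complementary double covers $u_i\colon C_i\to E$ and $v_i\colon C_i\to E_i$, where the elliptic curve $E$ is the same for both. Normalize $u_i$ so that the involution of $v_i$ changes its sign. Consider
$$
C_1\times C_2\longrightarrow E\times E_1\times E_2,\qquad
(x,y)\longmapsto\big(u_1(x)+u_2(y),\,v_1(x),\,v_2(y)\big).
$$
On a general fiber of $v_1\times v_2$, the first coordinate takes the four distinct values $\pm u_1(x)\pm u_2(y)$. So the map is birational onto a divisor $D$ of general type, and a resolution of $D$ has $\chi=1$. This resolution has irregularity four, whereas a theta divisor in an abelian threefold has irregularity three. Hence $D$ is not a theta divisor.
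\end{example}

\end{document}
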